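\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\def\R{\mathbb R}
\def\RP{\mathbb R\mathrm P}
\def\e{\varepsilon}
\def\s{\sigma}
\def\sgn{\mathop{\rm sgn}}
\def\fin{\hfill$\square$}
\def\head#1{\medskip\noindent{\bf #1}.\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{slemma}{Strand Lemma}
\newtheorem*{flemma}{Five-Tensor Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Plane Sections of Closed Hyperbolic Surfaces in $\RP^3$,\\
and a Proof of Arnold's Conjecture on Two Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\small{\bf Abstract.} We study closed connected surfaces embedded in real projective
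$3$-space all of whose points are hyperbolic. We show that such a surface has no
bitangent plane and that each of its plane sections is connected. From this, and from a
restriction on the order of its extreme tangents in a pencil of lines, we deduce the
three-dimensional case of a conjecture stated by Arnold in 1988: {\em each of the two
domains bounded by the surface contains a projective line}.}

\section{Introduction}

A closed connected surface of $\RP^3$ having only elliptic points bounds a convex body,
so it separates a point from a plane. The one-sheeted hyperboloid has only hyperbolic
points, and it separates two lines. Arnold \cite{A} conjectured that every closed
connected hypersurface of $\RP^n$ with nondegenerate second fundamental form separates
two subspaces, of the dimensions given by the signature of that form. We prove the
conjecture for $n=3$ (Theorem~\ref{lines}):
\medskip

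\noindent
{\em If all points of a closed connected surface embedded in $\RP^3$ are hyperbolic,
then there is a projective line on each side of the surface.}
\medskip

The closest earlier result concerns {\em $L$-convex-concave} bodies. Such a body misses
a line $L$, and its sections by the planes through $L$ are convex and depend concavely
on the plane.

\begin{theorem}{\rm (Khovanskii and Novikov \cite{KN1})}
Every $L$-convex-concave body of $\RP^3$ contains a line.
\end{theorem}

Here one of the two lines is given in advance, and the convexity of the sections allows
the use of Helly's theorem. In \cite{KN2} the same authors prove an affine version of
the conjecture for surfaces asymptotic to a quadratic cone, and show that it fails for
slightly different asymptotics.

Our first step is a hyperbolic counterpart of the convexity of closed elliptic surfaces
(Theorem~\ref{sections}):
\medskip

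\noindent
{\em The dual of a closed connected embedded hyperbolic surface is embedded. A tangent
plane cuts the surface along two non-contractible curves, and any other plane cuts it
along one oval.}
\medskip

These statements complement the global theorems of Uribe-Vargas \cite{UV} on hyperbolic
domains bounded by parabolic curves. Surfaces without parabolic curve were also studied
by Ovsienko and Tabachnikov \cite{OT}. Theorem~\ref{sections} resembles Ros's two-piece
property of minimal surfaces in $S^3$ \cite{Ros}, but the proof is different.

Several ideas below have antecedents. Configurations of five contacts with a line are
central in \cite{KN1}. The four-point configuration that we exclude is modelled on the
$T_4$ configurations of rank-one convexity \cite{Sz}. Our simplification of the plane
sections through a line is in the spirit of braid foliations \cite{BM}, and our count of
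zeros uses a simplicial Euler cocycle, as in \cite{Su}.

Section~\ref{background} fixes the notation. Section~\ref{results} contains the
statements and the definitions they require, and section~\ref{proofs} the proofs.

\section{Projective properties of hyperbolic surfaces}\label{background}

Throughout, $S$ is a smooth closed connected surface embedded in $\RP^3$, all of whose
points are hyperbolic. This condition survives $C^2$-small perturbations.

\head{The two sides}
The asymptotic directions form two line fields, the left one and the right one
\cite[Proposition~1]{UV}. Hence $\chi(S)=0$. A closed one-sided surface of $\RP^3$ has
odd Euler characteristic \cite{BW}. So $S$ is a torus, and its complement consists of
two open domains $U$ and $V$.

\head{Duality}
Write $T_q$ for the tangent plane at $q\in S$. These planes form an immersed hyperbolic
surface $S^\vee$ in the dual space, whose dual is $S$. For a point $x$ and a line
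$\lambda$, let $x^\vee$ and $\lambda^\vee$ be the sets of planes containing them. The
{\em contour}
$$\Gamma_x=\{q\in S:\ x\in T_q\}$$
parametrises the section of $S^\vee$ by $x^\vee$. It is smooth for $x\notin S$. For
$x\in S$ its only singularity is a node at $x$, with the asymptotic directions as
tangents.

A line $\lambda$ is tangent to $S$ exactly when $\lambda^\vee$ is tangent to $S^\vee$.
A transverse line has as many points on $S$ as there are tangent planes containing it.
This is Arnold's formula \cite{A}, obtained by computing $\chi(S)$ from the sections
through the line.

\head{The local model}
After rescaling, $S$ is near each point as close as we wish to the quadric $z=xy$, with
$V=\{z>xy\}$. The plane $z=\alpha x+\beta y+\gamma$ touches this quadric when
$\gamma=-\alpha\beta$, at the point $(x,y)=(\beta,\alpha)$.

An embedded circle in a projective plane is an {\em oval} if it is contractible, and a
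{\em pseudo-line} otherwise. An oval divides the plane into a disc and a M\"obius band.

\section{Statement of results}\label{results}

\subsection{Plane sections}

\begin{theorem}\label{sections}
$(a)$ Distinct points of $S$ have distinct tangent planes, so $S^\vee$ is embedded.

\noindent
$(b)$ The section $S\cap T_q$ consists of two pseudo-lines crossing at $q$ only. Every
non-tangent plane cuts $S$ along one oval, which is not contractible in $S$.

\noindent
$(c)$ One side $U^\vee$ of $S^\vee$ consists of the non-tangent planes that meet $U$ in
a M\"obius band. The other side $V^\vee$ consists of those that meet $V$ in a M\"obius
band. Dually, a point $x\notin S$ lies in $U$ exactly when $U^\vee\cap x^\vee$ is a
M\"obius band.
\end{theorem}

Thus $(S,U,V)$ and $(S^\vee,U^\vee,V^\vee)$ play symmetric roles. In the language of
\cite{UV}, the conodal curve of $S$ is empty.

\subsection{The two lines}

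\begin{theorem}\label{lines}
Each of the domains $U$ and $V$ contains a projective line.
\end{theorem}

The lines contained in an $L$-convex-concave body form a convex set. In general the
lines contained in $U$ need not even form a connected set.

\begin{example*}
Identify $\R^4$ with $\mathbb C^2$, and put $w=z_2/z_1=x+iy$ and $\tau=\arg z_1$. Every
smooth closed curve in the $w$-plane defines a hyperbolic torus ruled by Hopf fibres.
Take a thin convex curve containing the segments $y=\pm\e$, $|x|\le2$, and replace these
by
$$y=\pm\e+2\e\chi(x)\cos4\tau ,$$
where $0\le\chi\le1$, $\chi=1$ on $[-1,1]$, and $\chi$ is supported in $(-2,2)$. For
small $\e$ the new pieces are close to the quadric $y=0$, so the surface is hyperbolic.
Its thin side $U$ contains Hopf fibres near both ends.

A line in $U$ has the form $w=A+Be^{-2i\tau}$ with $|B|\le3\e$. If ${\rm Re}\,A=0$, then
$|{\rm Im}\,w-2\e\cos4\tau|<\e$ for all $\tau$. Averaging against $\cos 4\tau$ shows
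that this is impossible. So the lines at the two ends cannot be joined within $U$.
\end{example*}

\begin{remark*}
Arnold's conjecture has a second part (see \cite{KN2}), about the number of points in
which a line joining the two subspaces meets the hypersurface. We do not discuss it,
nor the case $n>3$.
\end{remark*}

\subsection{The graph of a flag}\label{graph}

\head{The two strips}
A {\em flag} $(p,\Pi)$ is a plane $\Pi$ with a point $p$ on it. Take a positive basis
$p,e_1,e_2,e_3$ of $\R^4$ whose first three vectors span $\Pi$. Let $e^1,e^2$ and
$\omega=e^3$ be the corresponding covectors of the dual basis. The maps
$$(t,c)\mapsto tp+\cos c\;e_1+\sin c\;e_2,\qquad
(\theta,c)\mapsto\theta\omega-\sin c\;e^1+\cos c\;e^2\eqno(1)$$
are the universal coverings of $\Pi\smallsetminus\{p\}$ and
$p^\vee\smallsetminus\{\Pi\}$. We call their domains the {\em first} and the {\em second
strip}, and complete them by the {\em side lines} $t=\pm\infty$ and $\theta=\pm\infty$.

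The {\em level} $c$ is drawn vertically. The deck transformation $g$ reverses the
horizontal coordinate and adds $\pi$ to $c$. The horizontal lines of level $c$ represent
a line $\lambda_c$, with $p\in\lambda_c\subset\Pi$, and its pencil $\lambda_c^\vee$.

A flag is {\em admissible} if $p\in\overline U$ and $\Pi\in\overline{U^\vee}$. It is a
{\em pole} if $p\in S$ and $\Pi=T_p$. Consider an admissible flag which is not a pole.
The closures of the lifts of the disc $V\cap\Pi$ to the first strip are discs
$D_k=g^kD_0$, $k\in\mathbb Z$. Likewise $V^\vee\cap p^\vee$ gives discs $D_k^\vee$ in
the second strip. The discs in each strip are disjoint and avoid the side lines, with
two exceptions:
\medskip

\noindent
(a) If $p\in S$, each $D_k$ meets one side line along a segment of length $\pi$, and
$D_k^\vee$ touches $D^\vee_{k+1}$ at one point, a {\em node}.

\noindent
(b) If $\Pi\in S^\vee$, the same happens with the strips exchanged.

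\begin{definition*}
Let $q\in S\cap\Pi$, with $q\ne p$ and $T_q\ne\Pi$. The point $q$ is an {\em upper tip}
(of sign $\s=+1$) if it lifts to a highest point of $D_0$. It is a {\em lower tip} (of
sign $\s=-1$) if it lifts to a lowest point of $D_1$.
\end{definition*}

\begin{proposition}\label{range}
The discs $D_k^\vee$ can be numbered so that $D_0$ and $D_0^\vee$ occupy the same
interval of levels $[c_-,c_+]$. A point $q$ is then an upper (lower) tip exactly when
$T_q$ is one for the dual surface.
\end{proposition}

If $c_+-c_-\le\pi$, some line $\lambda_c$ misses $V$. If $c_+-c_->\pi$ we call the flag
{\em overlapping}. In that case $D_0$ and $D_1$ both cross the zone
$Z=\{c_-+\pi\le c\le c_+\}$.

\head{Marks}
In case (a) we say that the flag has the {\em mark} $a$. It has two copies $a^+$ and
$a^-$, of signs $+1$ and $-1$. In the first strip, $a^+$ is the upper end of the side
segment of $D_0$, and $a^-$ is the lower end of the side segment of $D_1$, on the
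opposite side line. In the second strip both copies are the node $D_0^\vee\cap
D_1^\vee$. In case (b) we define the mark $b$ dually. Tips and copies of marks are
called {\em contacts}.

\head{The two orders}
In each strip, every contact of an overlapping flag lies on a {\em crosscut} of $Z$,
that is, an arc joining its two boundary levels. From an upper tip we descend inside
$D_0$, from a lower tip we ascend inside $D_1$, and from a node we do both. For a
contact on a side line we take that line.

A contact {\em precedes} another if it lies to the left of a crosscut of the latter.
Since descending and ascending arcs never cross, this does not depend on the crosscuts.
Each strip thus orders the contacts, the two copies of a mark being tied at a node.

\begin{definition*}
The {\em graph of an overlapping flag} has the tips and the marks as vertices. For two
vertices $z,z'$, of signs $\s,\s'$, put
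$$\e(z,z')=\begin{cases}\ \ \s\s'&\text{if the two orders agree on }z,z',\\
-\s\s'&\text{otherwise.}\end{cases}\eqno(2)$$
They are joined by an edge when $\e(z,z')=1$. Either copy of a mark gives the same
value.
\end{definition*}

Write $P_4$ for the path with four vertices.

\begin{theorem}\label{nopath}
The graph of an overlapping flag has no induced subgraph $P_4$.
\end{theorem}

If $\overline U$ contained no line, all admissible flags would overlap. We shall see
that Theorem~\ref{nopath} then forces a certain odd degree to vanish.

\section{The proofs of the theorems}\label{proofs}

\head{Conventions}
A set of vertices of a graph is a {\em module} if every other vertex is adjacent to all
of them or to none. The path $P_4$ has no module with two or three vertices. In a graph
given by (2), vertices of one sign that are consecutive in both orders form a module.

Reversing the direction of the levels exchanges `upper' and `lower'. We use this
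symmetry, and duality, without comment.

\subsection{Proof of Theorem~\ref{sections}}\label{proof-sections}

\head{Step 1: the contour is not a figure eight}
The contours $\Gamma_x$, $x\in S$, form a locally trivial family. So either the two
branches at the node always belong to different immersed circles, or they always belong
to one figure eight. Suppose the latter.

When $x$ leaves $S$, the figure eight becomes two circles on one side and one circle on
the other. The three circles bound a pair of pants in the torus $S$, so an odd number
of them are contractible in $S$. Hence the numbers $i_U$ and $i_V$ of contractible
circles arising in this way on the two sides are different.

Let $W$ be $U$ or $V$ with a thin collar removed. The pairs consisting of a point
$x\in W$ and a contractible component of $\Gamma_x$ form a finite covering $W'$ of $W$.
Lift each such component to the universal cover $\R^2$ of $S$ and take its barycentre.
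This defines a map $W'\to S$, whose degree on $\partial W'$ must be zero.

A circle arising from the node passes next to $x$. On the corresponding part of
$\partial W'$ our map is therefore homotopic to the covering projection (on a double
cover, if the circle passes there twice). That part contributes $i_W$ to the degree.
The other circles contribute equally for $U$ and for $V$. So $i_U=i_V$, a contradiction.

\head{Step 2: there is no bitangent plane}
Let $I=\{(x,q)\in S\times S:x\in T_q\}$. Let $I_+$ and $I_-$ consist of the pairs for
which $q$ lies on the circle of $\Gamma_x$ tangent at $x$ to one or the other asymptotic
field. These closed sets meet only in the diagonal, where they are the two sheets of
$I$. Off the diagonal they are open in $I$.

Fix $q$, and put $C_\pm=\{x:(x,q)\in I_\pm\}$. Each $C_\pm$ contains one branch of
$S\cap T_q$ at $q$, and $C_\pm\smallsetminus\{q\}$ is open and closed in
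$(S\cap T_q)\smallsetminus\{q\}$. The two immersed circles through $q$ thus cross
exactly once, so neither is contractible in $T_q$.

Suppose $T_{q'}=T_q$ with $q'\ne q$. One of the sets $C_\pm$, say $C_+$, misses $q'$.
Similarly, one of the two circles through $q'$ misses $q$. That circle is not
contractible, so it meets $C_+$, and therefore lies in $C_+$. Then $q'\in C_+$, a
contradiction. This proves $(a)$.

\head{Step 3: the sections are connected}
The two circles through $q$ are now pseudo-lines, and their complement in the torus is
a disc. All other components of $S\cap T_q$ are thus contractible in $S$, while either
smoothing of the two pseudo-lines is one essential oval.

It follows that the components contractible in $S$, of all plane sections, form an open
and closed proper subset of the connected manifold $\{(x,\Pi):x\in S\cap\Pi\}$. So there
are none. Since the sections form a locally trivial family over each side of $S^\vee$,
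we obtain $(b)$.

Crossing $S^\vee$ exchanges the two smoothings, and the M\"obius band lies in the domain
whose two sectors at the node have been joined. In the local model
$U^\vee=\{\gamma<-\alpha\beta\}$. The planes through $(0,0,-r)$ cut $U^\vee$ along
$\{\alpha\beta<r\}$, whose sectors are joined when $r>0$. This proves $(c)$. \fin

\subsection{The table of a line}

Let $\lambda$ be a line transverse to $S$. Its {\em table} has the points of
$\lambda\cap S$ as rows and the tangent planes through $\lambda$ as columns. The entry
$m(x,T_q)$ is $\pm1$ according as $(x,q)\in I_\pm$. A pseudo-line meets a line an odd
number of times, so we have the following {\em parity rule}: every row and every column
contains each sign an odd number of times.

The rows cut $\lambda$ into $U$- and $V$-{\em intervals}, and the columns cut
$\lambda^\vee$ into $U$- and $V$-{\em gaps} (lying in $U^\vee$ and $V^\vee$). We orient
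$\lambda$ and $\lambda^\vee$ together, by increasing $t$ and $\theta$ in (1).

\begin{definition*}
A {\em leaf} is an interval $(x,x')$ and a gap $(\Phi,\Phi')$ of the same type, such
that the rows $x,x'$ differ exactly in the columns $\Phi,\Phi'$, and the columns
$\Phi,\Phi'$ differ exactly in the rows $x,x'$. It is {\em positive} if $m(x,\Phi)=1$.
\end{definition*}

Deleting the rows and columns of a leaf gives a smaller table. It again has intervals
and gaps of alternating types, and obeys the parity rule.

\begin{lemma}\label{birth}
Let $\lambda$ be close to a line simply tangent to $S$ at $q$, and let it meet $S$ at
two points near $q$. These two rows and the two columns near $T_q$ form a leaf. With a
suitable naming of $I_\pm$, all such leaves are positive.
\end{lemma}

\begin{proof}
Off the diagonal the sign is locally constant on $I$. So the two rows agree in the other
columns, and the two columns agree in the other rows.

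In the local model take the line $y=kx$, $z=h$, with $hk>0$. Its rows are
$x=\pm\sqrt{h/k}$. Its columns are the planes $z=h+\tau(y-kx)$ with
$\tau=\pm\sqrt{h/k}$, tangent at $(\tau,-k\tau)$. A row and a point of tangency share
their $x$-coordinate if $x=\tau$, and their $y$-coordinate otherwise. The short interval
and the short gap are both of type $V$ for $k>0$, and of type $U$ for $k<0$. The sign of
the leaf is independent of $k$, and of $q$ by continuity.
\end{proof}

\head{Words}
A {\em window} is a flag $(p,\Pi)$ with $p\notin S$ and $\Pi\notin S^\vee$. Let
$p\in\lambda\subset\Pi$. Going round the oval $S\cap\Pi$, write down the rows in turn,
with exponent $+1$ where the level increases and $-1$ where it decreases. This is the
{\em word} of $\Pi$. It is cyclic and defined up to inversion. When $\Pi$ turns about
$\lambda$ we transport the direction of the levels continuously. The {\em dual word} is
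defined in the same way from $S^\vee\cap p^\vee$.

A leaf {\em avoids} the window if $p$ is outside its interval and $\Pi$ is outside its
gap. Such a leaf is {\em visible} if its rows are adjacent letters with opposite
exponents.

\begin{lemma}\label{exchange}
$(a)$ Two leaves have as many common rows as common columns. If they have exactly one of
each, they have the same sign, and deleting one or the other gives the same table, up to
renaming a row and a column.

\noindent
$(b)$ Let $\ell_1,\dots,\ell_n$ be leaves deleted successively from a table, and let $e$
be a leaf of that table. If no $\ell_i$ meets $e$, they can be deleted successively
after $e$. Otherwise let $\ell_j$ be the first to meet $e$. Then the remaining $\ell_i$
can be deleted successively after $e$, provided that the row and column of
$e\smallsetminus\ell_j$ are replaced by those of $\ell_j\smallsetminus e$.

These operations respect any word in which all the leaves concerned are visible.
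\end{lemma}

\begin{proof}
The rows of a leaf determine its columns, and conversely. Let two leaves have rows
$x,x'$ and $x',y$. If they had no common column, $y$ would agree with $x'$ in the
columns of the first leaf, and these columns would differ in the row $y$. So the columns
are $\Phi,\Phi'$ and $\Phi',\Psi$, where we allow either order.

The three rows agree outside the three columns, and conversely. Moreover
$m(x,\Phi)=m(x',\Phi')=m(y,\Psi)$. With the dual argument, this proves $(a)$. If both
leaves are visible, $x,x',y$ are consecutive letters with alternating exponents, so the
two words agree as well. Deletions of disjoint leaves commute, and $(b)$ follows.
\end{proof}

A {\em minor} is a table obtained from the table of a line by successive deletions of
leaves, all avoiding some window and visible in its word when they are deleted. A plane
{\em survives} if it lies in no deleted gap. Its word in the minor is obtained by erasing
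the deleted letters. Surviving points are defined similarly. Each interval and each gap
of a minor contains surviving elements of its own type, next to its ends.

\begin{lemma}\label{rotation}
Cut a minor at a surviving point $p$, and consider surviving planes only.

\noindent
$(a)$ The word is constant in each gap.

\noindent
$(b)$ Across a column it changes from $AB$ to $AB^{-1}$, where $A$ and $B$ consist of
the rows having one or the other entry in that column.

\noindent
$(c)$ In a $U$-gap, the ends of each $V$-interval not containing $p$ have opposite
exponents. The same holds with $U$ and $V$ exchanged.

\noindent
$(d)$ A leaf visible in one plane is visible in every plane outside its gap.
\end{lemma}

\begin{proof}
Statement $(d)$ follows from $(a)$ and $(b)$: at any other column the two rows are
adjacent letters of one block, and both blocks are nonempty.

For the table of a line, $(b)$ describes the two smoothings of a tangent section, and
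$(c)$ holds because the intervals in question are chords of a disc. Deleting a visible
leaf preserves $(b)$ and $(c)$, by $(d)$. Across the gap of that leaf, with rows $x,y$
written as letters, the word changes as follows:
$$(xA)(By)\ \longmapsto\ xAy^{-1}B^{-1}\ \longmapsto\ Ay^{-1}x^{-1}B .$$
Erasing $x$ and $y$ gives $AB$ at both ends. So $(a)$ is preserved too.
\end{proof}

\subsection{Strands, and the proof of Proposition~\ref{range}}

Take any window. After a small perturbation of $S$, each line $\lambda_c$ is transverse
to $S$ or has a single simple tangency. We make such perturbations whenever necessary.

Let $h<h'$ be transverse levels. Between them, the lifted section in each strip consists
of closed curves and arcs. An arc joining the two levels is a {\em strand}. A component
of the lift of $V$ (or $V^\vee$) between these levels is a {\em band} if it meets both
levels.

\begin{slemma}
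The table of $\lambda_{h'}$ can be reduced to the upper ends of the strands by deleting
successive positive leaves. These leaves avoid the window and are visible in both words.
The rows of each are the two ends of an arc, and so are its columns. The same holds for
$\lambda_h$ and the lower ends. The strands identify the two resulting minors.
\end{slemma}

\begin{proof}
Let $h'$ increase from $h$, starting with two empty lists of leaves. The critical points
of the level are the same in the two strips.

At a local minimum a visible leaf is born, by Lemma~\ref{birth}. Its rows and its
columns are the ends of the new arcs. Put it first in the list for $\lambda_{h'}$.

At a local maximum a visible leaf $e$ dies. Suppose a leaf of the list for
$\lambda_{h'}$ meets $e$. Apply Lemma~\ref{exchange}$(b)$. In each strip, the
replacement made there is exactly the joining of arcs at the maximum. We obtain the new
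list, and the remaining minor is unchanged, except that an end may move along its
prolonged strand.

If no leaf of the list meets $e$, then $e$ is a visible leaf of the remaining minor. In
each strip, its two strands join into an arc with both ends at level $h$. Append $e$ to
the list for $\lambda_h$.
\end{proof}

Call this minor $T[h,h']$. Its $V$-intervals are the bands of the first strip, in their
order, and its $V$-gaps are those of the second. Here the two unbounded bands count as
one when the side lines lie in the lift of $V$ or $V^\vee$. In particular, {\em the two
strips contain equally many strands}.

\head{Proof of Proposition~\ref{range}}
Let $p\in U$ and $\Pi\in U^\vee$. The first strip contains a strand exactly when
$[h,h']$ lies within the levels of some $D_k$, and similarly for the second. So the
intervals of levels agree. By continuity this holds for all admissible flags other than
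poles.

A point $q$ is an upper tip exactly when arbitrarily small enlargements of $V$,
supported arbitrarily near $q$, can raise $c_+$. Such a perturbation changes $S^\vee$
only near $T_q$, which proves the last assertion. \fin
\medskip

The Strand Lemma passes to minors in the following form. In the word of a window with
$p\in U$ and $\Pi\in U^\vee$, match the letters of exponent $+1$ with those of exponent
$-1$ as opening and closing brackets. We call the resulting pairs {\em upper pairs}. For
the table of a line they are the ends of the arcs above its level.

\begin{lemma}\label{heredity}
Let $T$ be a minor, with a surviving window such that $p\in U$ and $\Pi\in U^\vee$. Then
$T$ can be emptied by deleting successive positive leaves which avoid the window and
whose rows are upper pairs. Consequently, every leaf of type $V$ in a minor is positive,
and no two rows or columns of a minor are equal.
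\end{lemma}

\begin{proof}
For the table of a line, use the Strand Lemma with $h'$ so large that there are no
strands. By Lemma~\ref{rotation}$(d)$, each leaf deleted in forming $T$ is visible in
$\Pi$. So either it is an upper pair, or its deletion joins two upper pairs into one.
In both cases Lemma~\ref{exchange}$(b)$ gives the new sequence.

A given leaf of type $V$ has the sign of the first leaf of the sequence that meets it.
If two rows were equal, the first leaf containing one of them would not contain the
other, and its columns would differ in both. The same argument applies to columns.
\end{proof}

\subsection{Combs}

\begin{definition*}
A {\em comb} is a minor all of whose $V$-intervals are leaves. These leaves are its
{\em teeth}.
\end{definition*}

If all $V$-intervals of a minor but one are leaves, it is a comb. Indeed, by the parity
rule the two remaining rows agree in the columns of those leaves and differ in the two
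remaining columns, and dually.

Choose a surviving window in a $U$-interval and a $U$-gap of a comb. It orders the teeth
along $\lambda$ and along $\lambda^\vee$. Let $\s_i$ be the exponent of the first row of
the tooth $i$, and define $\e(i,j)$ by (2).

\begin{lemma}\label{signs}
For $i\ne j$, all entries in the rows of $j$ and the columns of $i$ equal $-\e(i,j)$.
\end{lemma}

\begin{proof}
Turn $\Pi$ forwards to the first column $\Phi$ of $i$. By Lemma~\ref{rotation}$(b)$,
crossing a column multiplies the exponent of each row by its entry, up to a common sign.
So crossing both columns of a tooth changes the exponents of that tooth only. Just
before $\Phi$, the tooth $j$ has the sign $\s_j'=-\s_j$ if it precedes $i$ on
$\lambda^\vee$, and $\s'_j=\s_j$ otherwise.

Let $m_j$ be the entry of $j$ in $\Phi$. Just after $\Phi$, the rows of $j$ have
exponents $\s'_jm_j$ and $-\s'_jm_j$. Both rows of $i$ have exponent $\s_i$, because $i$
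is positive. Apply Lemma~\ref{rotation}$(c)$ to the $U$-intervals between consecutive
teeth. It gives $\s'_jm_j=\s_i$ if $j$ precedes $i$ on $\lambda$, and $\s'_jm_j=-\s_i$
otherwise. Thus $m_j=-\e(i,j)$.
\end{proof}

So the {\em graph of a comb}, with an edge where $\e=1$, is determined by its entries,
which are symmetric in $i$ and $j$. For the minors $T[h,h']$ it can equally be computed
from the dual word.

\begin{lemma}\label{comb}
The graph of a comb is not $P_4$.
\end{lemma}

\begin{proof}
Suppose it is the path $1-2-3-4$. Moving the window across the interval or the gap of a
tooth changes the sign of that tooth only.

We first find a window in which all four signs are equal. Let $t_i$ and $\theta_i$
denote the positions of the teeth. If $p$ is placed next to the interval $i$ and $\Pi$
next to the gap $j$, a tooth $k\ne i,j$ gets the sign
$\s_k\sgn(t_k-t_i)\sgn(\theta_k-\theta_j)$, up to a common factor. The product of these
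expressions over $k=3,4$ and $(i,j)=(1,2),(2,1)$ is
$$\e(1,3)\,\e(1,4)\,\e(2,3)\,\e(2,4)=-1 .$$
So for one of the two choices the teeth $3$ and $4$ get equal signs. The teeth $1$ and
$2$ can be given that sign by choosing the sides on which $p$ and $\Pi$ are placed.

Next, every tooth is visible. Let $x,y$ be its rows. It has a neighbour and a
non-neighbour, so the other rows form two nonempty sets $A$ and $B$, according to their
entry in its columns. Apply Lemma~\ref{rotation}$(b)$ to both columns. Inside the gap,
the letters must occur in the cyclic order $x,A,y,B$. Hence $x$ and $y$ are adjacent in
the neighbouring gaps, and $(c)$ and $(d)$ apply.

Deleting a visible leaf amounts to pushing an arc of the oval $S\cap\Pi$ across an
interval of $\lambda$. So the word of the comb is that of an embedded oval. The disc it
bounds is cut by $\lambda$ into four caps and a central piece. A lift of the central
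piece lies between two consecutive lifts of $\lambda$, and teeth on its upper and lower
edges have opposite signs. Thus all four teeth lie on one edge, say the lower one.

The upper pairs are then the three $U$-intervals between consecutive teeth, and the pair
formed by the first and last rows. By Lemma~\ref{heredity}, one of those three intervals
is a leaf. It shares a row with two teeth, hence also a column with each. These teeth
are consecutive in both orders and form a module, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{nopath}}

Let $Q$ be a set of four vertices inducing $P_4$.

\head{Preparations}
Enlarge $V$ slightly near the tips in $Q$. We do this so that the upper ones become
nondegenerate maxima at one level slightly above $c_+$, and the lower ones become
nondegenerate minima at one level slightly below $c_-+\pi$. Choose $h'>c_+$ just below
these maxima, and $h<c_-+\pi$ just above these minima. We may {\em switch off} a tip by
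omitting its perturbation. Then $D_0$ reaches $h'$, and $D_1$ reaches $h$, only at tips
that are switched on. The same holds in the second strip.

For a set $\rho$ of marks, take a window very close to our flag, as follows. The point
$p$ is moved into $V$ if $a\in\rho$, and into $U$ otherwise. The plane $\Pi$ is moved
into $V^\vee$ if $b\in\rho$, and into $U^\vee$ otherwise. Put $T^\rho=T[h,h']$ for this
window.

In the first strip, the lift of $V$ is then a small modification of $\bigcup D_k$. The
side lines are added to it if $a\in\rho$. Consecutive discs are joined at the nodes if
$b\in\rho$, and separated otherwise. In the second strip $a$ and $b$ exchange roles.

\head{Step 1: no tip is joined to another vertex}
Let $u\in Q$ be an upper tip, and $z\in Q$ another upper tip or a mark. Say that they
are {\em joined above $r$} if $u$ and $z$ (or $z^+$) lie in one component of
$D_0\cap\{c\ge r\}$.

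This relation is the same in both strips. To see it, switch off all other tips, and take
$\rho=\{z\}$ if $z$ is a mark and $\rho=\emptyset$ otherwise. Switching $u$ on creates a
new band between $r$ and $h'$ exactly when $u$ is not joined to $z$. The two strips have
equally many strands both before and after.

Suppose that an upper tip is joined to another vertex above $h$, or that $Q$ has no
lower tip. In the second case such a joining occurs above some level, since $D_0$ is
connected. Take $r$ just below the highest level at which a joining occurs. For generic
$S$, the component $K$ concerned contains two tips, or one tip and one or two marks. It
contains the same vertices in both strips.

Every other vertex has a crosscut between $r$ and $h'$ that misses $K$. So the vertices
in $K$ are consecutive in both orders and form a module, which is impossible. The same
argument applies to lower tips. Thus $Q$ contains tips of both signs, and none is joined
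to another vertex between $h$ and $h'$.

\head{Step 2: at most one mark}
Let $\rho\subset Q$ have at most one element. A band must contain a tip that is switched
on, or else pass from the discs $D_k$ with $k\ge1$ to those with $k\le0$, through a node
or a side line. By Step~1, the $V$-intervals of $T^\rho$ therefore correspond to those
tips and to the mark in $\rho$. So do its $V$-gaps, and the orders are those of
\S\ref{graph}.

An upper tip is a leaf at level $h'$, and a lower tip is a leaf at level $h$, by
Lemma~\ref{birth}. Hence $T^\rho$ is a comb.

If $b\notin\rho$, we compute its graph from the word of the window. The deck
transformation $g$ reverses orientation, so the exponent of the left end of a band is
$+1$ for even discs and $-1$ for odd discs. This gives the signs of the tips. If
$a\in\rho$, move the cut just past the left unbounded band. Then $a$ becomes the last
tooth, with the sign of its copy on the right side line. If $b\in\rho$, use the dual
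word in the same way.

So {\em the graph of $T^\rho$ is the restriction of the graph of the flag}. By
Lemma~\ref{comb}, $Q$ contains both marks. Thus $Q=\{u,v,a,b\}$, with $u$ an upper tip
and $v$ a lower tip.

\head{Step 3: the bands for two marks}
In the first strip, call the marks {\em linked in $D_0$} if $a^+$ and $b^+$ lie in one
component of $D_0\cap\{c\ge h\}$. Call them {\em linked in $D_1$} if $a^-$ and $b^-$ lie
in one component of $D_1\cap\{c\le h'\}$. Use the same terms in the second strip.

The bands for $\rho=\{a,b\}$ arise from the bands $u,v,b$ for $\rho=\{b\}$ by adding the
side lines, which {\em absorb} the bands touching them. Suppose the band $b$ or $u$
touches a side line along $D_k$, with $k\le0$. For $u$, Step~1 excludes $k=0$. The band
then joins the upper node of $D_k$ to the side segment of $D_k$, above level $h$.
Applying $g^{-k}$, we see that the marks are linked in $D_0$. Similarly, $k\ge1$ gives a
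linking in $D_1$.

Hence $b$ is absorbed exactly when the marks are linked in one of the discs. The band
$u$ can be absorbed only if they are linked in $D_0$, and $v$ only if they are linked in
$D_1$. The second strip behaves in the same way, with $a$ and $b$ exchanged.

Counting strands with both tips off, we find that the marks are linked in one strip
exactly when they are linked in the other, though possibly in different discs. Counting
with one tip on, we find that it is absorbed in both strips or in neither.

\head{Step 4: linked marks}
If a tip is absorbed, the marks are linked in the same disc in both strips. As in
Step~1, they then form a module, which is impossible.

So neither tip is absorbed. Switch off $v$. The minor $T^{\{a,b\}}$ is now a comb with
two teeth, $u$ and another one, $e$. The band $b$ cannot cross the band $u$, so it
touches only one side line, and its strand on the other side is unchanged. Thus one row
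of $e$ is a row of $b$ in $T^{\{b\}}$. Dually, one column of $e$ is a column of $a$ in
$T^{\{a\}}$.

By Step~2 and the symmetry in Lemma~\ref{signs}, $\e(u,a)=\e(u,b)$. In the same way
$\e(v,a)=\e(v,b)$. Again $\{a,b\}$ is a module, which is impossible.

\head{Step 5: unlinked marks}
Now $T=T^{\{a,b\}}$ has four $V$-intervals and four $V$-gaps, named $u,v,a,b$, and $u$
and $v$ are leaves. The strands of $b$ in the first strip are those of $T^{\{b\}}$. The
strands of $a$ in the second strip are those of $T^{\{a\}}$.

Read the tables at level $h'$ for $u$, and at level $h$ for $v$. For each tip $z$, both
rows of $b$ have the entry $-\e(z,b)$ in the columns of $z$, and both columns of $a$
have the entry $-\e(z,a)$ in the rows of $z$. By parity, the rows of $a$ agree in the
columns of the tips, and the columns of $b$ agree in the rows of the tips.

For $\rho=\{b\}$ the section lifts to two curves running through the whole first strip
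in the same direction, and each supplies one strand of $b$. So the rows of $b$ have
equal exponents in the plane of the window, which lies in the gap $b$. By
Lemma~\ref{rotation}$(b),(c)$, the rows of $b$ differ in both columns of $b$. Dually,
the columns of $a$ differ in both rows of $a$.

By parity, the entries in the rows of $a$ and the columns of $b$ are all equal. Since no
two rows or columns of $T$ coincide, the rows of $a$ differ in the columns of $a$, and
the columns of $b$ differ in the rows of $b$. Parity now shows that $a$ and $b$ are
leaves.

Thus $T$ is a comb. Its graph agrees with that of $Q$ on the pairs formed by a tip and a
mark. Both graphs are given by (2) for the same cyclic orders, so they agree on all
pairs. This contradicts Lemma~\ref{comb} and proves Theorem~\ref{nopath}. \fin

\subsection{Five tensors of rank one}

Write $[\ ,\ ]$ for the determinant on $\R^2$. For tensors of rank one in
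$\R^2\otimes\R^2$ put
$$\langle\xi\otimes\eta,\xi'\otimes\eta'\rangle=[\xi,\xi'][\eta,\eta'] .$$
This extends to a symmetric bilinear form. A finite set of such tensors is {\em good} if
the products of distinct elements are nonzero, and the graph of positive products has no
induced $P_4$.

Put $n(\alpha)=(\sin\alpha,-\cos\alpha)$. A quadruple is {\em alternating} if, after
renumbering and invertible linear changes in the two factors, it consists of positive
multiples of
$$X_k=(-1)^k\,n(\alpha_k)\otimes n(\beta_k),\qquad
0\le\alpha_1<\dots<\alpha_4<\pi,\quad 0\le\beta_1<\dots<\beta_4<\pi .\eqno(3)$$
No linear form $[\xi,\xi_0][\eta,\eta_0]$ is positive on all four of these tensors.

Consider tensors in general position. Define an antisymmetric function of quadruples by
$$\kappa=\tfrac12\sgn\det(X_1,\dots,X_4)$$
if the quadruple is alternating, and $\kappa=0$ otherwise. For five tensors
$X_0,\dots,X_4$, the numbers $d_i=(-1)^i\det(X_0,\dots,\widehat X_i,\dots,X_4)$ satisfy
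$\sum d_iX_i=0$. Let $N$ be their common sign if they have one, and $0$ otherwise. Thus
$N$ counts, with sign, the zeros of the affine map of a $4$-simplex with these vertex
values.

\begin{flemma}
Five tensors of rank one in general position, each sufficiently close to a given good
set, satisfy $N=\delta\kappa$, where $\delta$ is the simplicial coboundary.
\end{flemma}

\begin{proof}
{\em A good set of at most five tensors with a positive linear relation contains an
alternating quadruple.} Pairing the relation with each tensor shows that every vertex
has a neighbour and a non-neighbour. A graph without induced $P_4$, on at least two
vertices, is disconnected or has disconnected complement \cite{Se}. So one of the two
graphs has a component with two vertices.

After linear changes and rescaling, these two tensors are $(1,0)\otimes(1,0)$ and
$(0,1)\otimes(0,1)$, and their products with the others are negative. Each other tensor
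is then $-\xi\otimes\eta$, with $\xi$ and $\eta$ both in the first quadrant or both in
the second. The off-diagonal entries must cancel, so both cases occur. This gives an
alternating quadruple.

Call $\xi'\otimes\eta'$ a {\em twin} of $\xi\otimes\eta$, relative to some other tensors
$\xi_k\otimes\eta_k$, if $[\xi,\xi_k][\xi',\xi_k]>0$ and $[\eta,\eta_k][\eta',\eta_k]>0$
for all $k$. No two members of an alternating quadruple are twins relative to the other
two.

{\em In a good set consisting of $(3)$ and a fifth tensor, the fifth is a twin of one of
the four.} The edges in (3) are $13$ and $24$. The neighbours of the fifth tensor form
the symmetric difference of $\{1,3\}$ and a cyclic interval of $\{1,2,3,4\}$. The ends
of this interval are the positions of its two factors among the $\alpha_k$ and among the
$\beta_k$. Three neighbours, or exactly one on each edge, would give an induced $P_4$.
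In the remaining cases the two positions coincide, or lie on the two sides of one $X_k$,
and the fifth tensor is a twin.

Replace now our five tensors by the nearby elements of the good set. If these contain no
alternating quadruple, then by the first assertion they have no nontrivial nonnegative
relation. Our five tensors then have neither such a relation nor an alternating
quadruple, and both sides of the formula vanish.

Otherwise our tensors are an alternating quadruple (3) and a twin $X_1'$ of, say, $X_1$.
Exactly two quadruples are alternating, those omitting $X_1$ or $X_1'$. So
$\delta\kappa$ is the average of the signs of the coefficients of $X_1$ and $X'_1$ in
the linear relation. If these signs differ, both sides vanish.

Suppose they agree. For $\{i,j,k\}=\{2,3,4\}$, the form
$[\xi,n(\alpha_i)][\eta,n(\beta_j)]$ vanishes on $X_i$ and $X_j$. It has the sign
$(-1)^{j+1}$ on $X_1$ and $X_1'$, and the sign $(-1)^j$ on $X_k$. Hence the coefficient
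of $X_k$ has the same sign as those of the twins, and $N=\delta\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{lines}}

It suffices to show that $\overline U$ contains a line when $S$ is real analytic.
Indeed, we can apply this to an analytic surface close to $S$ and lying inside $U$, and
then exchange $U$ and $V$.

Suppose that $\overline U$ contains no line. Then every admissible flag is overlapping
and, by analyticity, has finitely many tips.

\head{Step 1: a three-dimensional family of flags}
Choose generic $\Pi_0\in V^\vee$ and $q_0\in V$. Lift the discs $\overline U\cap\Pi_0$
and $\overline{U^\vee}\cap q_0^\vee$ to discs $\Delta$ and $\Delta^\vee$ in the unit
spheres of $\R^4$ and its dual. Put
$$M=\{(p,\omega)\in\Delta\times\Delta^\vee:\ \omega(p)=0\}.$$
This is a compact oriented $3$-manifold with piecewise smooth boundary. Its points are
admissible flags, and $\partial M$ consists of those with $p\in S$ or $\Pi\in S^\vee$.
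Since $\Delta^\vee$ is simply connected, we can choose $D_0$ continuously on $M$, up to
an irrelevant shift of levels by $2\pi$.

The poles in $M$ come from the transverse intersections of the curves $S\cap\Pi_0$ and
$\Gamma_{q_0}$. In the local model put $p=(x,y,xy-r)$ and $\gamma=-\alpha\beta-r'$. Near
a pole, $M$ is given by
$$r-r'=(x-\beta)(y-\alpha),\qquad r,r'\ge0 ,$$
and $x-\beta$, $y-\alpha$ are coordinates on $\partial M$. In two opposite quadrants
$p\in S$, and in the other two $\Pi\in S^\vee$.

Let $\nu$ be the unit conormal, pointing out of $V$, of the lift of $S$ to $S^3$. It is
an odd function. At a pole $\omega=\iota\,\nu(p)$, with $\iota=\pm1$.

{\em Each value of $\iota$ occurs at an odd number of poles.} To prove this, take an
oval $\mu$ bounding a plane disc in $V$, and push that disc slightly inside $V$. The
contours of its points form a solid torus mapped to $S$. The contours of its boundary
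points pass next to the corresponding points of $\mu$. So a nonzero multiple of $\mu$ is
homologous to a multiple of $\Gamma_{q_0}$. Both curves are simple, hence homologous up
to sign.

The ovals $\mu$ and $S\cap\Pi_0$ are homologous to the two smoothings of a tangent
section, so their intersection number in $S$ is $\pm2$. It follows that $\partial\Delta$
has intersection number $\pm1$ with each of the two lifts of $\Gamma_{q_0}$. These two
lifts correspond to the two values of $\iota$.

\head{Step 2: the flags near a pole}
At a pole, the two sectors of $V\cap\Pi$ at $p$ make $D_0$ meet both side lines. It
meets them in the same interval of levels, since otherwise it would cross $D_1$. Let $G$
be the interval of levels, of length less than $\pi$, between the sectors of $D_0$ and
those of $D_1$. In the second strip the corresponding interval is $G+j\pi$, for some
integer $j$.

For nearby flags the sectors become the convex regions bounded by the two branches of a
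hyperbola. In opposite quadrants of $\partial M$ with $p\in S$, the point $p$ lies on
different branches. So {\em $a^+$ lies on different side lines in opposite quadrants},
and dually the same holds for $b^+$.

The contacts of a nearby flag are of two kinds. A {\em far} contact is a tip close to
one of finitely many highest points of $D_0$, or lowest points of $D_1$, at the pole. We
call the limits of far contacts the tips of the pole. A {\em local} contact is close to
$p$ on $S$. At such a contact a line $\lambda_c$ supports one of the two convex regions,
and $|t|$ and $|\theta|$ are large.

The crosscuts of the far tips stay away from the side lines. So in the first order the
local contacts with $t<0$ come first, then the far tips, and then the local contacts
with $t>0$. The second order is similar.

Up to a small error, the levels of a local contact lie in $G$ and in $G+j\pi$. They
therefore differ by $j\pi$. The integer $j$ is the same at all poles, because the
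difference of the two levels of $a^+$ is continuous on the connected set of flags with
$p\in S$ and $\Pi\in U^\vee$.

At a local contact of sign $\s$, the conormal $\nu$ at the vector in (1) is a positive
multiple of $\s$ times the covector in (1) of the same level. This conormal is close to
$\sgn(t)\,\nu(p)$. Passing to the level shifted by $j\pi$, we obtain
$$\s\sgn(t\theta)=(-1)^j\iota\qquad\text{for every local contact.}\eqno(4)$$
Thus all local contacts have the same relation (2) to the far tips. We represent them by
one vertex in the {\em graph of the pole}.

This graph has no induced $P_4$ either. Otherwise enlarge $V$ slightly near the tips
involved, and turn $\Pi$ slightly about a line through $p$. Choose the level of that
line in the interior of $G$, below the upper tips and above the lower tips; this is
possible because no line of the pencil misses $V$. After a further small adjustment of
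$S$, those points are tips of the new flag, and its mark $a$ replaces the local vertex.
This contradicts Theorem~\ref{nopath}.

\head{Step 3: from contacts to tensors}
Let $f_0\in M$ not be a pole. Every contact of a nearby flag is close to a contact of
$f_0$ of the same sign, its {\em limit}. Crosscuts persist under small changes, so the
strict order relations between limits persist as well.

Give the contacts of $f_0$ angles $\alpha,\beta\in[0,\pi]$ representing the two orders,
with the values $0$ and $\pi$ reserved for the left and right side lines. Give each
contact of a nearby flag the angles of its limit. At a pole do the same for the far
tips, and give each local contact angles in $\{0,\pi\}$ according to the signs of $t$
and $\theta$.

Choose a finite cover of $M$ by such neighbourhoods, so that each pole lies in its own
neighbourhood only. Average the angles with a partition of unity, and attach to a
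contact of sign $\s$ the tensor
$$X=\s\,n(\alpha)\otimes n(\beta).$$
The two copies of a mark get the same tensor. At a pole, all local contacts get the
tensor $(-1)^j\iota\,E$, where $E=(0,1)\otimes(0,1)$, by (4).

Consider two contacts of one flag. In each neighbourhood, either their two differences
of angles lie strictly between $0$ and $\pi$ in absolute value, or both lie in
$\{0,\pm\pi\}$ and the tensors coincide. A nonzero difference always has the sign given
by the corresponding order. These properties survive averaging.

So two contacts either have the same tensor or satisfy $\sgn\langle X,X'\rangle=\e$. By
Theorem~\ref{nopath} and Step~2, {\em the tensors of each flag form a good set}. The
tensors of a nearby flag are close to that set.

Write $X_{00},X_{01},X_{10},X_{11}$ for the entries of $X$. Then
$X_{00}=\s\sin\alpha\sin\beta$, and it vanishes for marks. For the mark $a$ we have
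$X_{01}=0$ and $X_{10}=\mp\sin\beta$, according as $a^+$ lies on the left or the right
side line. For $b$ the indices are exchanged.

\head{Step 4: the degree vanishes}
Triangulate $M$ finely, and triangulate $W=M\times[-1,1]$ without adding vertices. At an
interior vertex of $M$, choose an upper tip for the top copy and a lower tip for the
bottom copy. At a vertex of $\partial M$ use one mark for both copies; at a pole use the
local tensor.

Perturb the chosen tensors into general position among tensors of rank one, with
$X_{00}>0$ at the top and $X_{00}<0$ at the bottom. They define a piecewise linear map
$\Psi:W\to\R^2\otimes\R^2$.

By compactness, the Five-Tensor Lemma applies to every $4$-simplex if the mesh and the
perturbation are small. The degree of $\Psi|_{\partial W}$ about the origin is therefore,
up to sign,
$$N(W)=\delta\kappa(W)=\kappa(\partial W).$$
At the top and at the bottom $X_{00}$ has constant sign, so no quadruple there is
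alternating. On a simplex of $\partial M\times[-1,1]$ the tensors are close to at most
two tensors, so no quadruple there is alternating either. The degree is zero.

\head{Step 5: the degree is odd}
Let $\Psi_0:\partial M\to\{X_{00}=0\}$ be the piecewise linear map defined by the
unperturbed tensors. It stays away from the origin, since the tensors of two marks are
never opposite. On $\partial M\times[-1,1]$ the map $\Psi$ is close to $\Psi_0$, and it
sends the top and the bottom into opposite half-spaces. So the degrees of
$\Psi|_{\partial W}$ and $\Psi_0$ agree up to sign.

Away from the poles, the side lines containing $a^+$ and $b^+$ are locally constant. So
there is no cancellation in the entries $X_{01}$ and $X_{10}$ of $\Psi_0$. These entries
vanish together only in a small region around each pole, where the partition of unity
reduces to one function. There $\Psi_0=(-1)^j\iota\,E$.

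A loop round this region crosses the four quadrants of $\partial M$. By Step~2, it meets
in turn marks with $X_{10}$ of one sign, with $X_{01}$ of one sign, with $X_{10}$ of the
other sign, and with $X_{01}$ of the other sign. Hence $(X_{01},X_{10})$ winds once round
the origin.

Compute the degree of $\Psi_0$ along the ray through $E$. Each pole with
$\iota=(-1)^j$ contributes $\pm1$, and there is no other contribution. By Step~1 the
degree is odd. This contradicts Step~4 and proves Theorem~\ref{lines}. \fin

\end{document}
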